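# The circular law for matrices with independent rows and concentrated quadratic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The limiting singular value distribution of a random matrix with independent isotropic rows is universal as soon as quadratic forms in the rows concentrate. The corresponding statement for the eigenvalues, the circular law, has been available only for special kinds of dependence within a row, because its proofs need bounds on the smallest singular value. We prove the circular law, together with the universality principle of Tao and Vu for deterministic shifts, for all independent rows whose quadratic forms concentrate at a polylogarithmic rate. No density, symmetry or product structure is assumed. Four-wise independent entries and tensor products are covered. Following Steinberger's treatment of leverage values, we bound the quantity of interest on one side by its ridge regularization and close the gap in the mean. The smallest singular value is never estimated, and under our conditions it can be almost exponentially small.

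## 1. Introduction

Completing a line of work that runs through Ginibre [11], Girko [12] and Bai [4], Tao and Vu [20] determined the limiting eigenvalue distribution of an $n\times n$ matrix $X$ with i.i.d. entries of mean zero and variance one. Write $\mu_A$ for the empirical distribution of the eigenvalues of $A$. They showed that
$$\mu_{D+X/\sqrt n}-\mu_{D+G/\sqrt n}\ \longrightarrow\ 0,\tag{1.1}$$
where $G$ has standard Gaussian entries and $D$ is any deterministic matrix whose squared Frobenius norm is $O(n)$. For $D=0$ the common limit is the uniform distribution on the unit disc.

In a data matrix the rows $x_1,\dots,x_n$ are independent, but the entries of a row usually are not. For singular values this causes no difficulty. If the rows are isotropic, the Marčenko–Pastur law holds whenever
$$\omega_n:=\max_i\ \sup_{0\le M\le I}\ \frac1n\,\mathbb E\,\big|x_iMx_i^*-\mathbb E[x_iMx_i^*]\big|\ \longrightarrow\ 0.\tag{1.2}$$
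See Bai and Zhou [5], Pajor and Pastur [16], and Yaskov [21], who also proves a converse. Stronger forms of (1.2) have recently been shown to give the anisotropic local law [14] and the Tracy–Widom law [10].

Whether concentration of quadratic forms also determines the eigenvalues has, to our knowledge, remained open at any rate of concentration. The closest work is that of Adamczak [1, 2]. Under a condition of this kind he identifies the limiting singular value distribution of every shift $X/\sqrt n-zI$. He deduces the circular law for log-concave rows, for which the smallest singular value can be bounded. Other dependent models have each required an invertibility estimate of their own. Examples are Markov matrices [7], rows with a prescribed sum [15] and exchangeable entries [3]; see also the survey [8].

Here we show that (1.1) holds in probability for all independent isotropic rows with
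$$\omega_n=o(\log^{-6}n).\tag{1.3}$$
Thus, up to a power of $\log n$, the condition that governs the singular values governs the eigenvalues too. The rows may be discrete and need not be identically distributed. They may also have different covariance matrices, if $G$ is chosen accordingly.

Our starting point is Steinberger's analysis of the $F$-test [19, Lemmas 6.3 and C.2]. He shows that the leverage values of a random design concentrate, without assuming a lower bound on the smallest eigenvalue. Ridge regularization gives a quantity that depends only on quadratic forms and bounds the leverage from one side. Exchangeability and a trace identity then give the mean, and the two facts together force convergence. We apply this scheme to $\log|\det(A-zI)|$, which is also bounded on one side by its ridge version.

No trace identity is available for the mean, and the main new step is a dimension count that replaces it (Lemma 5.3). Suppose that a row of $A-zI$ is extremely close to the span of other rows, for a typical $z$. Then it remains so at many points near $z$. The associated null vectors are approximate eigenvectors for distinct eigenvalues, so they are linearly independent. The row is therefore confined near an affine subspace of large codimension, which (1.3) makes unlikely.

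Several other ingredients are known. We use Girko's Hermitization [12], and the expression of determinants and inverse Gram matrices through distances, as in [20]. Sah, Sahasrabudhe and Sawhney [18] also bound the determinant directly, for sparse matrices with independent entries. Their proof reveals rows and columns and uses Littlewood–Offord estimates. Averaging invertibility bounds over $z$ is familiar from the study of pseudospectra [6].

Section 2 states the main result, and Section 3 gives a version that needs no concentration. Section 4 discusses the assumptions and gives examples. The proofs are in Section 5, with three lemmas proved in the appendices.

## 2. Model formulation and main results

For each $n$, let $x_1,\dots,x_n$ be random row vectors in $\mathbb C^n$, forming the matrix $X$, and put $\Sigma_i=\mathbb E[x_i^*x_i]$. The rows need not be centered. Let $D$ be a deterministic $n\times n$ matrix with rows $d_i$. Dependence on $n$ is suppressed. We compare
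$$A=D+X/\sqrt n\qquad\text{and}\qquad \tilde A=D+G/\sqrt n .$$
Here $G$ is independent of $X$ and has independent, circularly symmetric complex Gaussian rows $g_i$ with $\mathbb E[g_i^*g_i]=\Sigma_i$. The quantity $\omega_n$ is defined by (1.2), and Assumptions (A1)–(A3) are listed in Section 2.1.

**Theorem 2.1.** *Suppose that (A1) holds and that one of the following cases applies, where $c_0>0$ is a constant.*

1. *$\Sigma_i\ge c_0I$ for all $i$, and $\omega_n=o(\log^{-6}n)$.*
2. *$\Sigma_i\ge c_0I$ for all $i$, and the standardized rows $\xi_i=x_i\Sigma_i^{-1/2}$ satisfy*
$$\operatorname{Var}[\xi_iM\xi_i^*]\le\kappa_n\operatorname{tr}(M^2)+\gamma_n(\operatorname{tr}M)^2\tag{2.1}$$
*for all Hermitian $M$, with $\kappa_n=o(n/\log^6n)$ and $\gamma_n\to0$.*
3. *Assumptions (A2) and (A3) hold.*

*Then, for every bounded continuous $f:\mathbb C\to\mathbb R$,*
$$\int f\,d\mu_A-\int f\,d\mu_{\tilde A}\ \longrightarrow\ 0\quad\text{in probability.}$$

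**Corollary 2.2.** *Let the rows of $X$ be independent with $\Sigma_i=I$. In each of the three cases, $\mu_{X/\sqrt n}$ converges weakly in probability to the uniform distribution on the unit disc.*

*Proof.* Take $D=0$. Then $G$ has i.i.d. standard complex Gaussian entries, for which the circular law holds [11, 20]. ∎

**Remark 2.3 (On the smallest singular value).** Our assumptions imply no polynomial lower bound on the smallest singular value, even for typical $z$. Let $\ell=\lfloor n/\log^4n\rfloor$, and let $X$ be Gaussian with its first $\ell$ columns set to zero. Let $D$ be a nilpotent Jordan block on the first $\ell$ coordinates. Case 3 applies, by Chebyshev's inequality. However, $v=(1,z,\dots,z^{\ell-1},0,\dots,0)'$ satisfies $\|(A-zI)v\|=|z|^\ell$ for every $z$.

**Remark 2.4 (On what is left open).** Some concentration is necessary. If $x_i$ is uniform on $\{\pm\sqrt n\,e_1,\dots,\pm\sqrt n\,e_n\}$, then $\Sigma_i=I$, but every eigenvalue of $X/\sqrt n$ has modulus $0$ or $1$. We do not know whether $\omega_n\to0$ suffices without any rate. In particular, we do not recover the sparse circular law [17, 18] when the number of nonzero entries per row grows very slowly. Almost sure convergence is not addressed.

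### 2.1. Technical conditions

We write $\|\cdot\|$ for the Euclidean and spectral norms and $\|\cdot\|_F$ for the Frobenius norm. The standard basis rows are $e_i$, and $[n]=\{1,\dots,n\}$. All projections are orthogonal. The positive and negative parts of the logarithm are $\log_+$ and $\log_-$.

**(A1)** The rows $x_i$ are independent. There is a constant $C_0$ such that $\|\Sigma_i\|\le C_0$ for all $i$ and $\|D\|_F^2\le C_0n$.

**(A2)** $\omega_n\to0$.

**(A3)** There are $c\in(0,1]$, a positive sequence $q_n=o(\log^{-3}n)$, and Borel sets $\mathcal G_i$ with $\min_i\mathbb P(x_i\in\mathcal G_i)\to1$, such that
$$\mathbb P\big(\|x_iP\|^2\le c\operatorname{rank}P,\ x_i\in\mathcal G_i\big)\le q_n$$
for all large $n$, all $i$ and all projections $P$ of rank at least $q_nn$.

## 3. Hermitization without concentration of quadratic forms

Only (A1) and (A3) are needed to pass from singular values to eigenvalues. For $z\in\mathbb C$ and $\eta\ge0$, set
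$$Y=A-zI,\qquad U_\eta(z)=\frac1{2n}\log\det(YY^*+\eta^2I).$$
Then $U_0(z)=n^{-1}\log|\det Y|$ and $U_0\le U_\eta$. For $f\in C_c^\infty(\mathbb C)$, Green's formula gives
$$\int f\,d\mu_A=\frac1{2\pi}\int\Delta f(z)\,U_0(z)\,dz,\tag{3.1}$$
where $dz$ is planar Lebesgue measure.

**Theorem 3.1.** *Under (A1) and (A3), for all $R\ge1$ and $t>0$,*
$$\lim_{\eta\downarrow0}\ \limsup_{n\to\infty}\ \mathbb P\Big(\int_{|z|\le R}|U_\eta(z)-U_0(z)|\,dz>t\Big)=0 .$$

**Corollary 3.2.** *Assume (A1) and (A3). Suppose that, for almost every $z$, the singular value distribution of $A-zI$ converges weakly in probability to a non-random law $\nu_z$. Then $\mu_A$ converges weakly in probability to $\Delta u/(2\pi)$, where $u(z)=\int\log s\,\nu_z(ds)$.*

*Proof.* We have $\mathbb E\|Y\|_F^2=O(n)$, locally uniformly in $z$. By uniform integrability, for each $\eta>0$,
$$U_\eta\ \longrightarrow\ u_\eta:=\tfrac12\int\log(s^2+\eta^2)\,\nu_z(ds)$$
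in $L^1_{\rm loc}$, in probability. By Theorem 3.1, the functions $u_\eta$ are Cauchy in $L^1_{\rm loc}$ as $\eta\downarrow0$. They therefore converge in $L^1_{\rm loc}$ to their monotone limit $u$, and $U_0\to u$ in $L^1_{\rm loc}$ in probability. Now apply (3.1). Tightness follows from Schur's inequality $\int|\lambda|^2d\mu_A\le\|A\|_F^2/n$. ∎

## 4. Discussion of the technical assumptions

Cases 1 and 2 of Theorem 2.1 are contained in case 3 (Lemma A.1). Assumption (A3) concerns only subspaces of nearly proportional dimension, which is why it follows from concentration. It says nothing about an individual linear form in $x_i$, whereas classical invertibility estimates rest on anti-concentration of such forms.

For real rows it is enough to check (2.1) for real symmetric $M$. The variance condition in [19, Assumption (A1).(d)] gives (2.1) with $\kappa_n=O(1)$. As in that paper, no rate is imposed on $\gamma_n$. In the following examples the rows are real, centered and isotropic.

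*Four-wise independence.* The variance of a quadratic form involves only moments of order at most four. If the entries of each row are four-wise independent with fourth moments at most $K_n$, then (2.1) holds with $\kappa_n=K_n+2$ and $\gamma_n=0$. Hence $K_n=o(n/\log^6n)$ suffices. This includes uniformly chosen words of a binary linear code of dual distance at least five, written with signs. Such a row can be generated from $O(\log n)$ random bits.

*Tensor products.* Let $n=p^d$, and let each row be a tensor product of $d$ independent vectors in $\mathbb R^p$. Suppose that these have independent standardized entries with bounded fourth moments. Integrating out one factor changes $x_iMx_i^*$ by $O(p^{d-1/2})$ in $L^1$. Doing this for each factor in turn gives $\omega_n=O(d/\sqrt p)$. Case 1 therefore applies for all $d\le p^{1/15}$.

*Independent blocks.* Suppose that each row consists of independent blocks of length at most $\ell$, and that the entries have bounded fourth moments. The variance bound of [9] gives $\omega_n=O(\sqrt{\ell/n})$. So $\ell=o(n/\log^{12}n)$ suffices, whatever the dependence inside the blocks.

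*Poincaré inequality.* If the rows have Poincaré constant at most $K_n$, then (2.1) holds with $\kappa_n=4K_n$ and $\gamma_n=0$. Log-concave rows have $K_n=O(\log n)$ by [13]. We thus recover the circular law of [2], in probability.

*I.i.d. entries of finite variance.* Here (A2) follows by truncation, and (A3) follows from the distance estimate [20, Proposition 5.1]. Case 3 then gives (1.1) in probability, without inverse Littlewood–Offord theory.

## 5. Proofs of main results

### 5.1. Outline

Let $\tilde U_\eta$ be the analogue of $U_\eta$ for $\tilde A$. By Lemma A.1 we may assume that both $X$ and $G$ satisfy (A1)–(A3). If $f$ is smooth and supported in $\{|z|\le R\}$, then (3.1) gives
$$\Big|\int f\,d\mu_A-\int f\,d\mu_{\tilde A}\Big|\le\frac{\|\Delta f\|_\infty}{2\pi}\int_{|z|\le R}\big(|U_0-U_\eta|+|U_\eta-\tilde U_\eta|+|\tilde U_\eta-\tilde U_0|\big)\,dz .$$
For fixed $\eta$, the middle term vanishes in mean by Lemma 5.1 below. Theorem 3.1 controls the other two terms. Letting $n\to\infty$ and then $\eta\downarrow0$ proves Theorem 2.1 for such $f$. Schur's inequality and uniform approximation extend it to bounded continuous $f$.

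It remains to prove Lemma 5.1 and Theorem 3.1. From now on $R\ge1$ is fixed, and $C$ denotes absolute constants. The rows of $A$ and $Y$ are $a_i$ and $y_i=a_i-ze_i$.

### 5.2. Universality of the regularized potential

**Lemma 5.1.** *Under (A1) and (A2), for every $\eta>0$,*
$$\sup_{|z|\le R}\mathbb E|U_\eta(z)-\tilde U_\eta(z)|\to0 .$$

*Proof.* Replace the rows of $X$ by those of $G$, one at a time. At step $i$, let $Y_{-i}$ be the current shifted matrix without row $i$, and put $Q=(Y_{-i}^*Y_{-i}+\eta^2I)^{-1}$. Then $Q$ is independent of $(x_i,g_i)$ and $0\le\eta^2Q\le I$. Inserting a row $y$ adds $\log(1+yQy^*)$ to the regularized log-determinant. This is $-\log(1-h)$, where $h$ is the ridge leverage of that row.

Put $b_i=d_i-ze_i$ and $s_i=b_iQb_i^*+\operatorname{tr}(\Sigma_iQ)/n$. For $y=b_i+x_i/\sqrt n$,
$$\mathbb E|yQy^*-s_i|\le\eta^{-2}\big(\omega_n+2\sqrt{C_0/n}\,\|b_i\|\big).$$
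The same bound holds for $g_i$, with the same $s_i$ and with $C_0/\sqrt n$ in place of $\omega_n$. The function $\log(1+s)$ is 1-Lipschitz on $[0,\infty)$, and $n^{-1}\sum_i\|b_i\|\le\sqrt{C_0}+R$. Summing over $i$ and dividing by $2n$ finishes the proof. ∎

### 5.3. The contribution of very small distances

In this subsection and the next, $z$ is uniformly distributed on $\{|z|\le R\}$ and independent of everything else. Expectations include the average over $z$.

Fix $I\subset[n]$ and put $S=[n]\setminus I$. For $w\in\mathbb C$, let
$$V(w)=\{v\in\mathbb C^n:(a_l-we_l)v=0\text{ for all }l\in S\}.$$
This space has dimension at least $|I|$. For $i\in I$ and a row vector $a$, define
$$\delta_i(a,w)=\operatorname{dist}\big(a-we_i,\ \operatorname{span}\{a_l-we_l:l\in S\}\big)=\sup_{v\in V(w),\,\|v\|\le1}|(a-we_i)v| .$$
The next two lemmas are proved in Appendix B.

**Lemma 5.2.** *(a) If $\Psi$ is a nonzero vector-valued polynomial of degree at most $n$, then for every $h\in\mathbb C$,*
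$$\mathbb E\,\big|\log\|\Psi(z+h)\|-\log\|\Psi(z)\|\big|\le4n|h| .$$
*(b) If $p$ is a monic polynomial, then $\big(\mathbb E[(\log_-|p(z)|)^2]\big)^{1/2}\le\deg p$.*

**Lemma 5.3.** *Let $n\ge\max(4,R)$ and $j\ge1$. Fix a point $z$ with $|z|\le R$ and rows $a_l$, $l\in S$, of norm at most $n$. For $i\in I$, let*
$$\mathcal E_{i,j}=\big\{a:\ \|a\|\le n,\ \ \delta_i(a,z+n^{-7}\zeta)\le n^{-11j}\text{ whenever }\zeta^j=1\big\}.$$
*Let $r$ be the number of $i\in I$ with $\mathcal E_{i,j}\ne\emptyset$. Then there is a projection $P$ of rank $rj$ such that*
$$\|(a-a')P\|\le1/n\qquad\text{for all }i\in I\text{ and }a,a'\in\mathcal E_{i,j}.$$
*In particular, $rj\le n$.*

The number $r$ and the projection $P$ do not depend on the rows indexed by $I$. This lets us use the randomness of those rows under the following condition.

**Condition (C).** The rows $a_i$ are independent and $\|a_i\|\le n$ almost surely. There are a fixed set $B\subset[n]$ and numbers $c_1\in(0,1]$ and $q\ge1/n$, with $n\ge\max(4,R,1/c_1)$, such that
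$$\mathbb P\big(\|(a_i-b)P\|^2\le c_1\operatorname{rank}(P)/n\big)\le q\tag{5.1}$$
for all $i\notin B$, all row vectors $b$ and all projections $P$ of rank at least $qn$.

**Lemma 5.4.** *Assume (C) and $I\cap B=\emptyset$, and write $\delta_i=\delta_i(a_i,z)$. Then*
$$\sum_{i\in I}\mathbb E\big[\log(1/\delta_i)\,\mathbf 1\{\delta_i\le n^{-12}\}\big]\le C\,qn\log^2n .$$

*Proof.* We first show that, for every $j\ge1$,
$$\sum_{i\in I}\mathbb P(a_i\in\mathcal E_{i,j})\le qn/j.\tag{5.2}$$
Condition on $z$ and on the rows in $S$, and apply Lemma 5.3. If $rj<qn$, the conditional sum is at most $r<qn/j$. Otherwise, apply (5.1) to each nonempty $\mathcal E_{i,j}$, with $b$ any of its elements. Since $n^{-2}\le c_1rj/n$, the sum is at most $rq\le qn/j$. This proves (5.2).

Next we compare $\delta_i$ with the distances at nearby points. For $T\subset[n]$, let $\Psi_T(w)$ be the vector of maximal minors of the matrix with rows $a_l-we_l$, $l\in T$, and put $\Psi_\emptyset=1$. This is a polynomial of degree at most $n$. One of its coordinates is, up to sign, the characteristic polynomial of the principal submatrix $A_{TT}$. By the Cauchy–Binet formula,
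$$\delta_i(a_i,w)=\|\Psi_{S\cup\{i\}}(w)\|\big/\|\Psi_S(w)\|$$
for all but finitely many $w$. Hadamard's inequality gives $\|\Psi_S(z)\|\le n^{2n}$. Together with Lemma 5.2(b), this yields
$$\big(\mathbb E[\log_+^2(1/\delta_i)]\big)^{1/2}\le3n\log n.\tag{5.3}$$

Let $N$ be the power of two in $(n,2n]$. Let $\mathcal R_i$ be the event that $\delta_i(a_i,z+n^{-7}\zeta)\le e\,\delta_i$ for all $N$-th roots of unity $\zeta$. By Lemma 5.2(a) and Markov's inequality,
$$\mathbb P(\mathcal R_i^c)\le N\cdot8n\cdot n^{-7}\le16n^{-5}.$$
By (5.3) and the Cauchy–Schwarz inequality, the events $\mathcal R_i^c$ contribute at most $12n^{-1/2}\log n$ to the sum in the lemma.

Finally, put $L_i=\log(1/\delta_i)/(12\log n)$ and let $j\le N$ be a power of two. On $\mathcal R_i$, the inequality $L_i\ge j$ implies $a_i\in\mathcal E_{i,j}$, because $en^{-12j}\le n^{-11j}$. The sets $\mathcal E_{i,N}$ are empty, since $rN\le n$ forces $r=0$. Hence $L_i<N$ on $\mathcal R_i$, and on that event
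$$L_i\mathbf 1\{L_i\ge1\}\le\sum_{j=1,2,4,\dots,N/2}2j\,\mathbf 1\{a_i\in\mathcal E_{i,j}\}.$$
By (5.2), the events $\mathcal R_i$ contribute at most $24\,qn\log n\,\log_2N$. Since $qn\ge1$, the claim follows. ∎

### 5.4. Removing the regularization

We now prove Theorem 3.1. Because $U_\eta\ge U_0$, it is enough to bound the mean of $U_\eta-U_0$ outside an event of vanishing probability. Fix $\eta\in(0,1/4)$.

#### 5.4.1. Reduction to Condition (C)

By (A1), $\mathbb P(\max_i\|a_i\|>n)\le\mathbb E\|A\|_F^2/n^2\to0$. Let $B$ be the set of $i$ for which $x_i\notin\mathcal G_i$ or $\|a_i\|>n$. Replace every row of $A$ of norm greater than $n$ by zero. This changes $A$ with vanishing probability. Put $m=|B|$ and $\beta=m/n$, so that $\mathbb E\beta\to0$.

Given $B$, the rows are independent. For large $n$, each row outside $B$ has been conditioned on an event of probability at least $1/2$. We claim that (C) holds conditionally, with
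$$c_1=c/2,\qquad q=2q_n+2/n .$$
Indeed, let $P$ have rank $k\ge qn$, and let $P'$ project onto $\{v\in\operatorname{range}P:(d_i-b)v=0\}$. Then $\operatorname{rank}P'\ge k-1\ge\max(k/2,q_nn)$ and $\|(a_i-b)P\|\ge\|x_iP'\|/\sqrt n$. So (5.1) follows from (A3).

Until the last step we condition on $B$ and assume $\beta\le1/2$. Write $\Theta=\mathbb E[\|Y\|_F^2/n\mid B]$. The unconditional mean of $\Theta$ is bounded in terms of $C_0$ and $R$. The matrix $H=YY^*$ is almost surely invertible, since $z$ has a density.

Let $\Pi$ be the coordinate projection onto $[n]\setminus B$. We split $2n(U_\eta-U_0)=F_1+F_2$, where
$$F_1=\log\frac{\det(H+\eta^2\Pi)}{\det H},\qquad F_2=\log\frac{\det(H+\eta^2I)}{\det(H+\eta^2\Pi)} .$$

#### 5.4.2. The rows outside $B$

We create exchangeability by listing $[n]\setminus B$ in an independent, uniformly random order $i_1,\dots,i_{n-m}$. Put
$$I_k=\{i_1,\dots,i_k\},\qquad h_k=\operatorname{dist}\big(y_{i_k},\operatorname{span}\{y_l:l\notin I_k\}\big),\qquad t_k=c_1k/n .$$
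We have $\mathbb P(h_k^2\le t_k)\le qn/k$. For $k\ge qn$ this follows from (5.1), and for smaller $k$ it is trivial. Given $I_k$, the index $i_k$ is uniform on $I_k$. Splitting according to whether $h_k>n^{-12}$ and using Lemma 5.4, we obtain
$$\mathbb E\log_+\frac{t_k}{h_k^2}\le24\log n\cdot\frac{qn}k+2\,\mathbb E\big[\log(1/h_k)\mathbf 1\{h_k\le n^{-12}\}\big]\le\frac{C\,qn\log^2n}{k}.\tag{5.4}$$

Now take $k=\lceil\eta n\rceil\le n/2$ and $T=[n]\setminus I_{k-1}$. Let $H_T$ and $\Pi_T$ be the principal submatrices on $T$. Then $\det H=\det H_T\prod_{l<k}h_l^2$. Applying Fischer's inequality to $H+\eta^2\Pi$ gives
$$F_1\le\log\frac{\det(H_T+\eta^2\Pi_T)}{\det H_T}+\sum_{l<k}\log\frac{1+\|y_{i_l}\|^2}{h_l^2}.\tag{5.5}$$

By Hadamard's inequality, the first term of (5.5) satisfies
$$\log\det(I+\eta^2\Pi_TH_T^{-1}\Pi_T)\le\sum_{i\in T\setminus B}\log\big(1+\eta^2(H_T^{-1})_{ii}\big).$$
Here $1/(H_T^{-1})_{ii}$ is the squared distance from $y_i$ to the span of the other rows in $T$. Given $T$, the index $i_k$ is uniform on $T\setminus B$. The mean of the first term is therefore at most
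$$n\,\mathbb E\log\Big(1+\frac{\eta^2}{h_k^2}\Big)\le n\Big(\frac{\eta^2}{t_k}+\mathbb E\log_+\frac{t_k}{h_k^2}\Big)\le n\Big(\frac{\eta}{c_1}+\frac{Cq\log^2n}{\eta}\Big).$$

For the second term of (5.5), use $\mathbb E\|y_{i_l}\|^2\le2\Theta$, the estimate (5.4), and
$$\sum_{l<k}\log(1/t_l)\le\eta n\log\frac e{c_1\eta}.$$
Altogether,
$$\frac{\mathbb EF_1}n\le\frac\eta{c_1}+\eta\log\frac e{c_1\eta}+2\eta\Theta+\frac{Cq\log^3n}\eta.\tag{5.6}$$

#### 5.4.3. The rows in $B$

If $m=0$, then $F_2=0$. Otherwise, let $Y_B$ and $Y_{B^c}$ consist of the rows in $B$ and outside $B$. Taking Schur complements gives
$$F_2=\log\det(Z+\eta^2I)-\log\det Z,$$
where
$$Z=Y_BQY_B^*,\qquad Q=(I+\eta^{-2}Y_{B^c}^*Y_{B^c})^{-1}.$$
Put $K=1+\|Y\|_F^2/(m\eta^2)$. The arithmetic–geometric mean inequality gives $\det(Z+\eta^2I)\le K^m$.

Write $Y_B=H_B^{1/2}O$, where $O$ has orthonormal rows. Since $(OQO^*)^{-1}\le OQ^{-1}O^*$ and $\operatorname{tr}(OQ^{-1}O^*)\le mK$, the same inequality gives
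$$\det Z\ge K^{-m}\det H_B\ge K^{-m}|\det(A_{BB}-zI)|^2 .$$
The last step is the Cauchy–Binet formula. Lemma 5.2(b) and the bound $\log(1+s)\le\sqrt s$ now yield
$$\mathbb EF_2/n\le2\beta+2\sqrt{\beta\Theta}/\eta.\tag{5.7}$$

It remains to average (5.6) and (5.7) over $B$ on the event $\{\beta\le1/2\}$, whose probability tends to one. We have $q\log^3n\to0$, $\mathbb E\beta\to0$ and $\mathbb E\Theta=O(1)$. Hence
$$\limsup_{n\to\infty}\mathbb E\big[(U_\eta(z)-U_0(z))\mathbf 1\{\beta\le1/2\}\big]=O\big(\eta\log(1/\eta)\big).$$
Markov's inequality gives Theorem 3.1, and with it Theorem 2.1. ∎

## Appendix A. Auxiliary results of Section 4

**Lemma A.1.** *Assume (A1). Each of cases 1 and 2 of Theorem 2.1 implies (A2) and (A3). If $X$ satisfies (A3), then $G$ satisfies (A2) and (A3).*

*Proof.* Let $P$ be a projection of rank $k$. We may assume $c_0\le1$.

In case 1, (A2) is immediate. Moreover $\mathbb E\|x_iP\|^2\ge c_0k$, so Markov's inequality gives
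$$\mathbb P(\|x_iP\|^2\le c_0k/2)\le\frac{2n\omega_n}{c_0k}.$$
Thus (A3) holds with $\mathcal G_i=\mathbb C^n$ and $q_n=\sqrt{2\omega_n/c_0}+1/n$.

In case 2, applying (2.1) to $\Sigma_i^{1/2}M\Sigma_i^{1/2}$ gives $\omega_n\le C_0\sqrt{\kappa_n/n+\gamma_n}\to0$. Let $\mathcal G_i$ be defined by $\|\xi_i\|^2\ge n/2$. Its complement has probability at most $4(\kappa_n/n+\gamma_n)$. Put
$$M=\Sigma_i^{1/2}P\Sigma_i^{1/2}-n^{-1}\operatorname{tr}(\Sigma_iP)\,I .$$
Then $\operatorname{tr}M=0$ and $\operatorname{tr}(M^2)\le C_0^2k$. If $x_i\in\mathcal G_i$ and $\|x_iP\|^2\le c_0k/4$, then $\xi_iM\xi_i^*\le-c_0k/4$. By Chebyshev's inequality, this has probability at most $16C_0^2\kappa_n/(c_0^2k)$. So (A3) holds with $q_n=(4C_0/c_0)\sqrt{\kappa_n/n}+1/n$.

For the last claim, $\operatorname{Var}[g_iMg_i^*]\le C_0^2\operatorname{tr}(M^2)$, which gives (A2). For large $n$ and $k\ge q_nn$, Assumption (A3) for $X$ implies $\operatorname{tr}(\Sigma_iP)\ge ck/2$. Therefore
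$$\mathbb P(\|g_iP\|^2\le ck/4)\le\frac{16C_0^2}{c^2k}.$$
This is (A3) for $G$, with $c/4$ in place of $c$ and $\max(q_n,n^{-1/3})$ in place of $q_n$. ∎

## Appendix B. Proofs of auxiliary results of Section 5.3

*Proof of Lemma 5.2.* For every $\lambda\in\mathbb C$ we have $\mathbb E|z-\lambda|^{-1}\le2$ and $\mathbb E[\log_-^2|z-\lambda|]\le1$. Part (b) follows by factoring $p$ and using Minkowski's inequality.

For a scalar polynomial, part (a) follows by summing over the roots $\lambda$ the bound
$$\big|\log|z+h-\lambda|-\log|z-\lambda|\big|\le|h|\big(|z-\lambda|^{-1}+|z+h-\lambda|^{-1}\big).$$
In general, let $g$ be a standard complex Gaussian row vector. For $v\ne0$, the difference $\log\|v\|-\mathbb E_g\log|gv|$ is a constant. Apply the scalar case to $g\Psi$, which is almost surely a nonzero polynomial, and average over $g$. ∎

*Proof of Lemma 5.3.* We may assume $r\ge1$. Put $\tau=n^{-11j}$, $w_\zeta=z+n^{-7}\zeta$ and $I'=\{i\in I:\mathcal E_{i,j}\neq\emptyset\}$.

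Complete the given rows to an $n\times n$ matrix $A'$ as follows. For $i\in I'$, take any element of $\mathcal E_{i,j}$ as row $i$. For $i\in I\setminus I'$, take zero. Put $T=n^7(A'-zI)$. Then $\|T\|\le n^7(n^{3/2}+R)\le n^9$.

For each $j$-th root of unity $\zeta$, choose an $r$-dimensional subspace
$$W_\zeta\subset\{v\in V(w_\zeta):v_i=0\text{ for all }i\in I\setminus I'\}.$$
This is possible because $\dim V(w_\zeta)\ge|I|$ and only $|I|-r$ conditions are imposed.

Let $v\in W_\zeta$. The coordinates of $(A'-w_\zeta I)v$ vanish on $S$ and on $I\setminus I'$. On $I'$ they are at most $\tau\|v\|$ in modulus. Hence $\|(T-\zeta I)v\|\le n^8\tau\|v\|$. By telescoping,
$$\|T^sv-\zeta^sv\|\le jn^{9j}\tau\|v\|,\qquad0\le s<j.\tag{B.1}$$

Now take arbitrary $v_\zeta\in W_\zeta$, and put $u=\sum_\zeta v_\zeta$ and $\sigma=\sum_\zeta\|v_\zeta\|$. Fourier inversion on the $j$-th roots of unity gives
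$$v_\zeta=\frac1j\sum_{s=0}^{j-1}\zeta^{-s}\sum_{\xi^j=1}\xi^sv_\xi .$$
By (B.1), the inner sum differs from $T^su$ by at most $jn^{9j}\tau\sigma$ in norm. Summing the resulting bounds over $\zeta$ gives
$$\sigma\le jn^{9j}\|u\|+j^2n^{-2j}\sigma .$$
Since $j^2n^{-2j}\le1/2$, we conclude that
$$\sigma\le2jn^{9j}\|u\|.\tag{B.2}$$
Thus the sum of the spaces $W_\zeta$ is direct and has dimension $rj$. Let $P$ be the projection onto it.

If $a,a'\in\mathcal E_{i,j}$, then
$$|(a-a')v_\zeta|\le|(a-w_\zeta e_i)v_\zeta|+|(a'-w_\zeta e_i)v_\zeta|\le2\tau\|v_\zeta\| .$$
With (B.2) this gives $|(a-a')u|\le4jn^{-2j}\|u\|\le\|u\|/n$ for every $u$ in the range of $P$. ∎

## References

1. Adamczak, R. (2011). On the Marchenko–Pastur and circular laws for some classes of random matrices with dependent entries. *Electron. J. Probab.* **16**.
2. Adamczak, R. (2013). Some remarks on the Dozier–Silverstein theorem for random matrices with dependent entries. *Random Matrices Theory Appl.* **2**.
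3. Adamczak, R., Chafaï, D. and Wolff, P. (2016). Circular law for random matrices with exchangeable entries. *Random Structures Algorithms* **48**.
4. Bai, Z. D. (1997). Circular law. *Ann. Probab.* **25**.
5. Bai, Z. D. and Zhou, W. (2008). Large sample covariance matrices without independence structures in columns. *Statist. Sinica* **18**.
6. Banks, J., Garza-Vargas, J., Kulkarni, A. and Srivastava, N. (2023). Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. *Found. Comput. Math.* **23**.
7. Bordenave, C., Caputo, P. and Chafaï, D. (2012). Circular law theorem for random Markov matrices. *Probab. Theory Related Fields* **152**.
8. Bordenave, C. and Chafaï, D. (2012). Around the circular law. *Probab. Surv.* **9**.
9. Bryson, J., Vershynin, R. and Zhao, H. (2021). Marchenko–Pastur law with relaxed independence conditions. *Random Matrices Theory Appl.* **10**.
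10. Chen, G. and Lyu, X. (2026). Tracy–Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.
11. Ginibre, J. (1965). Statistical ensembles of complex, quaternion, and real matrices. *J. Math. Phys.* **6**.
12. Girko, V. L. (1984). The circular law. *Teor. Veroyatnost. i Primenen.* **29**.
13. Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inven. Anal.*
14. Ma, R. and Misiakiewicz, T. (2026). The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.
15. Nguyen, H. H. and Vu, V. (2013). Circular law for random discrete matrices of given row sum. *J. Comb.* **4**.
16. Pajor, A. and Pastur, L. (2009). On the limiting empirical measure of eigenvalues of the sum of rank one matrices with log-concave distribution. *Studia Math.* **195**.
17. Rudelson, M. and Tikhomirov, K. (2019). The sparse circular law under minimal assumptions. *Geom. Funct. Anal.* **29**.
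18. Sah, A., Sahasrabudhe, J. and Sawhney, M. (2025). The sparse circular law, revisited. *Bull. Lond. Math. Soc.* **57**.
19. Steinberger, L. (2016). The relative effects of dimensionality and multiplicity of hypotheses on the $F$-test in linear regression. *Electron. J. Stat.* **10**, 2584–2640.
20. Tao, T. and Vu, V. (2010). Random matrices: universality of ESDs and the circular law. With an appendix by M. Krishnapur. *Ann. Probab.* **38**.
21. Yaskov, P. (2016). Necessary and sufficient conditions for the Marchenko–Pastur theorem. *Electron. Commun. Probab.* **21**.
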